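# Poisson statistics of the solitons created by a random initial condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the statistics of the solitons that the focusing nonlinear Schrödinger equation creates from a long random pulse. The pulse may be any stationary absolutely regular process that is not a fixed function, or a white noise with constant mean. Nothing is assumed about its amplitude, its moments, the regularity of its law or its rate of mixing. We prove that the soliton eigenvalues obey a Thouless formula, that almost all of them are simple with exponentially localized eigenfunctions, and that near a typical point they converge to a Poisson process with uniformly distributed positions. For white noise, and for pulses made of independent pieces, the phases become independent and uniform away from some exceptional curves.

## 1. Introduction

This paper describes the solitons that the focusing nonlinear Schrödinger (NLS) equation
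$$i\partial_tU+\partial_x^2U+2|U|^2U=0$$
creates from a long random pulse
$$U_0(x)=V(x)\mathbf 1_{[0,R]}(x),\qquad R\to\infty .$$
The inverse scattering transform encodes each soliton by two complex numbers. An eigenvalue $\zeta_j$ of the non-self-adjoint Zakharov–Shabat problem gives its amplitude and velocity. A norming constant $b_j$ gives its position and phase.

Fedrizzi [8] showed that a rapidly oscillating perturbation of a box acts on the eigenvalues as a white noise, and computed their first order displacement when the noise is weak. The last section of [8] points out the lack of a general theory of soliton creation for noise that is neither weak nor rapidly oscillating. We give such a theory for long pulses. The density of solitons depends on the process $V$, but their local statistics turn out to be universal.

For white noise, a formula for the density was derived, without a rigorous proof, by Kazakopoulos and Moustakas [17]. In work on soliton gases, independent eigenvalues [12] or independent uniform phases [10] are taken as part of the model. For self-adjoint random operators, Poisson statistics go back to Molchanov [21] and Minami [20]; see also [11], and Han [15] for the one-dimensional Bernoulli model. In the non-self-adjoint setting, the limiting density is known for products of independent matrices [6, 13]. We know of no earlier proof of Poisson statistics for the bulk of the solitons, even for white noise.

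The usual tools are missing in our setting. There is no spectral theorem, no independence and no Minami estimate, and eigenvalues could a priori be multiple.

The main results are stated in Section 2, the central one being Theorem 2.4. In Section 3 we resample finite pieces of the pulse to show that the Lyapunov exponent is positive almost everywhere for the density of solitons. In Section 4 we prove that the transfer matrix of an interval grows at the Lyapunov rate for any spectral parameter and vector that can be predicted from outside the interval. Section 5 deduces localization and simplicity: a multiple eigenvalue would make its own decaying direction predictable. Poisson statistics are proved in Section 6 and the phases are studied in Section 7. Three technical lemmas are left to the Appendix.

Several ideas are borrowed. Section 3 adapts the use of holonomies and of the invariance principle in [2, 4, 18], and Section 4 starts from an argument of Furstenberg and Kifer [9]. Testing one interval at the eigenvalues of another is a classical device in localization proofs, see for instance [16]. The shape of the eigenfunctions is the one found for independent real matrices in [14].

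## 2. The inverse scattering transform and the main results

### 2.1. The scattering problem

For $\zeta=\xi+i\eta$, the Zakharov–Shabat system is
$$\partial_x\Psi=\begin{pmatrix}-i\zeta& iV\\ i\overline V& i\zeta\end{pmatrix}\Psi. \tag{2.1}$$
Let $T_{x,y}(\zeta)\in SL_2(\mathbb C)$ be its transfer matrix from $x$ to $y$. It is entire in $\zeta$. Since $\partial_x|\Psi|^2=2\eta(|\psi_1|^2-|\psi_2|^2)$, for every potential we have
$$\|T_{x,y}(\zeta)\|\le e^{|\eta||y-x|}. \tag{2.2}$$
In particular $T_{x,y}(\zeta)\in SU(2)$ for real $\zeta$.

Write $f_{x,y}$ for the upper left entry of $T_{x,y}$. The solitons created by $U_0$ correspond to the zeros $\zeta_j=\xi_j+i\eta_j$ of $f_{0,R}$ in the upper half-plane $\mathbb C^+$; see [1]. We list them with multiplicity. The eigenfunctions and norming constants are given by
$$\Psi_j(x)=T_{0,x}(\zeta_j)e_1,\qquad \Psi_j(R)=b_je^{i\zeta_jR}e_2 .$$
We take $R$ to be an integer. The *centre* $x_j$ is the first point at which $|\Psi_j|$ attains its maximum over the integers of $[0,R]$.

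### 2.2. The random pulse

The *cells* of $V$ are the functions $V_k=V(k+\cdot)|_{[0,1]}$, $k\in\mathbb Z$. Let $\beta(n)$ be the total variation distance between the joint law of $(V_k)_{k<0}$ and $(V_k)_{k\ge n}$ and the product of their laws. A stationary sequence is *absolutely regular* if $\beta(n)\to0$.

**Hypothesis 2.1.** One of the following holds.

(a) The cells form a stationary, absolutely regular sequence in $L^1([0,1];\mathbb C)$, and $V_0$ is not almost surely equal to a fixed function.

(b) $V=q+\sigma_1\dot W^{(1)}+i\sigma_2\dot W^{(2)}$, where $q\in\mathbb C$, $(\sigma_1,\sigma_2)\in\mathbb R^2\setminus\{0\}$, and the $W^{(i)}$ are independent Wiener processes.

Case (a) contains all finitely dependent pulses and all pulses driven by a stationary aperiodic Harris recurrent Markov chain [5]. Case (b) contains the limit systems of [8]. There (2.1) is read in the Stratonovich sense. Conjugating by the solution $G(x)\in SU(2)$ at $\zeta=0$ turns it into an ordinary differential equation. So $T_{x,y}$ is again entire, satisfies (2.2), and depends continuously on the path $G$.

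Hypothesis 2.1 is assumed throughout. The Lyapunov exponent
$$\gamma(\zeta)=\inf_n\frac1n\mathbb E\log\|T_{0,n}(\zeta)\|$$
is subharmonic on $\mathbb C$, and $0\le\gamma\le|\eta|$. Let $\mu$ be the restriction to $\mathbb C^+$ of the measure $\frac1{2\pi}\Delta\gamma$.

### 2.3. Results

**Theorem 2.2.** *The measure $\mu$ is nonzero. There is an open set $\mathcal R\subset\mathbb C^+$, of full area and full $\mu$-measure, on which $\gamma$ is positive and continuous. Almost surely, $R^{-1}\sum_j\delta_{\zeta_j}\to\mu$ vaguely on $\mathbb C^+$.*

**Theorem 2.3.** *Let $K\subset\mathcal R$ be compact. Almost surely, for large $R$, all eigenvalues in $K$ are simple zeros of $f_{0,R}$, and their mutual distances are at least $e^{-o(R)}$. Uniformly over these eigenvalues and over $x\in[0,R]$,*
$$\log|\Psi_j(x)|=\gamma(\zeta_j)\big(x_j-|x-x_j|\big)+o(R).$$
*In particular, $\log|b_j|=\eta_jR+\gamma(\zeta_j)(2x_j-R)+o(R)$.*

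We say that point processes $\Pi_{R,z}$ converge to $\Pi$ *at typical points of* $B\subset\mathbb C^+$ if
$$\int_{K\cap B}\big|\mathbb Ee^{-\Pi_{R,z}(\varphi)}-\mathbb Ee^{-\Pi(\varphi)}\big|\,d\mu(z)\longrightarrow0$$
for every compact $K\subset\mathbb C^+$ and every continuous, compactly supported $\varphi\ge0$. Since $\mu$ need not have a density, we measure the distance from $z$ by
$$t_{R,z}(\zeta)=R\,\mu\big(D(z,|\zeta-z|)\big),$$
where $D(z,r)$ is the open disc.

**Theorem 2.4.** (a) *At typical points of $\mathbb C^+$, the process $\{(t_{R,z}(\zeta_j),\,x_j/R)\}$ converges to the Poisson process of unit intensity on $[0,\infty)\times[0,1]$.*

(b) *Let $\varrho$ be the density of the absolutely continuous part of $\mu$. At typical Lebesgue points of $\mu$ with $0<\varrho(z)<\infty$, the process*
$$\big\{\big(\sqrt{R\varrho(z)}\,(\zeta_j-z),\;x_j/R\big)\big\}$$
*converges to the Poisson process of unit intensity on $\mathbb C\times[0,1]$.*

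**Theorem 2.5.** *Suppose that the cells are independent, or that $V$ is as in case* (b). *There is a locally finite union $\Gamma$ of analytic arcs such that, at typical points outside $\Gamma$, Theorem 2.4 holds with $\arg b_j$ as a third coordinate. In the limit these phases are independent and uniform, and independent of the other coordinates.*

**Remark 2.6.** Take $q=0$ and $\sigma_1=\sigma_2=\sigma$. As computed in [17], the variable $w=(|\psi_1|^2-|\psi_2|^2)/|\Psi|^2$ is a diffusion with invariant density proportional to $e^{\eta w/\sigma^2}$ on $[-1,1]$, and $\partial_x\log|\Psi|=\eta w$. With $y=\eta/\sigma^2$ this gives
$$\gamma=\sigma^2(y\coth y-1),\qquad \varrho=\frac{y\coth y-1}{\pi\sigma^2\sinh^2y}.$$
Theorem 2.2 thus proves the density formula of [17]. For $\log|b_j|$, a Gaussian law with variance of order $R\log R$ was proposed there. Theorems 2.3 and 2.4 show that the law is instead asymptotically uniform on an interval of length $2\gamma R$.

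## 3. Positivity of the Lyapunov exponent

Put $A_k=T_{k,k+1}$. By (2.2), the sequence $\omega=(A_k)$ lies in a compact metrizable space $\Omega$. Its law $\mathbb P$ is absolutely regular, so all nonzero powers of the shift $\theta$ are ergodic. We set
$$\mathcal F_x=\sigma(A_k:k<x),\qquad\mathcal F^y=\sigma(A_k:k\ge y),\qquad\mathcal O_{x,y}=\mathcal F_x\vee\mathcal F^y .$$
Measurability is understood modulo null sets.

When $\gamma(\zeta)>0$, Oseledets' theorem gives an unstable line $u(\omega)$ and a stable line $s(\omega)\ne u(\omega)$. The first is $\mathcal F_0$-measurable and the second is $\mathcal F^0$-measurable.

Fix $m\ge1$. Obtain $\omega'$ from $\omega$ by resampling $A_0,\dots,A_{m-1}$ according to their conditional law given $\mathcal O_{0,m}$. Obtain $\omega''$ from $\omega$ by independently resampling $A_{-m},\dots,A_{-1}$ given $\mathcal O_{-m,0}$. Both sequences have law $\mathbb P$. Define the entire matrix functions
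$$H_+=T_{0,m}(\omega)^{-1}T_{0,m}(\omega'),\qquad H_-=T_{-m,0}(\omega'')T_{-m,0}(\omega)^{-1}.$$
Let $\mathcal H_\omega$ be the support of the conditional law of $(H_+,H_-)$ given $\omega$. Recall that two elements of $SL_2(\mathbb C)$ have a common eigenvector exactly when their commutator has trace $2$.

**Lemma 3.1.** *For a suitable $m$, the support of the law of $(H_+,H_-)$ contains a pair $(h_+,h_-)$ with nonconstant traces and with $\operatorname{tr}[h_+,h_-]\not\equiv2$.*

*Proof.* By Lemma A.1, these properties hold whenever the potentials are integrable and both resamplings change them.

In case (a), take $m=3g$. The joint law of the cells in $[g,2g)$ and the cells outside $[0,m)$ is within $3\beta(g)$ of the product law. Hence $\mathbb P(\omega'=\omega)\le\pi_g+3\beta(g)$, where $\pi_g$ is the largest atom of the law of $g$ consecutive cells. Looking at $j$ widely spaced cells gives $\limsup_g\pi_g\le\pi_1^j$ for every $j$, and $\pi_1<1$. So $\mathbb P(\omega'=\omega)\to0$, and likewise for $\omega''$.

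In case (b), take $m=1$. By the support theorem [24], the support of $A_0$ contains the transfer matrices of the constant potentials $q+\sigma_1t_1+i\sigma_2t_2$, with $t_1,t_2\in\mathbb R$. ∎

We fix such a pair and define the closed discrete set
$$\mathcal E=\{\operatorname{tr}[h_+,h_-]=2\}\cup\{\operatorname{tr}h_+\operatorname{tr}h_-=0\}\cup\{(\operatorname{tr}h_+)'=0\}.$$
Let $Z=\{\zeta\in\mathbb C:\gamma(\zeta)=0\}$ and $\mathcal R=\mathbb C^+\setminus(Z\cup\mathcal E)$.

**Lemma 3.2.** *Fix $\zeta$. Let $\nu_\omega$ take values in a separable metric space on which $SL_2(\mathbb C)$ acts continuously, and satisfy $\nu_{\theta\omega}=A_0(\zeta)\nu_\omega$. Suppose that $\nu$ is both $\mathcal F_0$-measurable and $\mathcal F^0$-measurable. Then almost surely $H_\pm(\zeta)\nu_\omega=\nu_\omega$ for all pairs in $\mathcal H_\omega$.*

*Proof.* The sequences $\omega$ and $\omega'$ agree before $0$ and from $m$ on. So $\nu_{\omega'}=\nu_\omega$ and $\nu_{\theta^m\omega'}=\nu_{\theta^m\omega}$ almost surely, which gives $H_+\nu_\omega=\nu_\omega$. The argument for $H_-$ is the same. Stabilizers are closed, so the identities extend to the support. ∎

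**Proposition 3.3.** (a) *For $\zeta\in\mathcal R$, the line $s$ is not $\mathcal F_0$-measurable and the line $u$ is not $\mathcal F^0$-measurable.*

(b) *For $\zeta\in Z\setminus\mathcal E$, there are positive definite Hermitian forms $Q_\omega(\zeta)$ of determinant one with two almost sure properties. The matrix $A_0(\zeta)$ is an isometry from $Q_\omega$ to $Q_{\theta\omega}$, and all pairs in $\mathcal H_\omega$ are $Q_\omega$-unitary at $\zeta$.*

(c) *The set $Z\cup\mathcal E$ has zero area and zero $\Delta\gamma$-measure, and $\mu\ne0$.*

*Proof.* Let $\zeta\notin\mathcal E$. Pairs close to $(h_+,h_-)$ have, at $\zeta$, nonzero traces and no common eigenvector. A matrix that exchanges two lines has trace zero, so these pairs preserve no set of one or two lines. With positive probability $\mathcal H_\omega$ contains such a pair. Lemma 3.2 now gives (a).

For (b), take an invariant probability measure of the projective skew product on $\Omega\times\mathbb P^1(\mathbb C)$ with marginal $\mathbb P$. Its conditional measures satisfy $\nu_{\theta\omega}=A_0\nu_\omega$. The invariance principle ([18]; [2], Theorem B) states that, when the exponent vanishes, every such family is $\mathcal F^0$-measurable. Applied to the inverse cocycle, it gives $\mathcal F_0$-measurability. So $\mathcal H_\omega$ preserves $\nu_\omega$.

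By the first paragraph and ergodicity, $\nu_\omega$ has no atom of mass at least $1/2$. It therefore has a conformal barycentre [7] in hyperbolic three-space, which is the space of positive Hermitian forms of determinant one. The barycentre is equivariant, and we take it as $Q_\omega$.

For (c), part (b) shows that $Z\setminus\mathcal E$ lies in $\{\operatorname{tr}h_+\in[-2,2]\}$, a set of locally finite length. At a nonisolated point $\zeta_0$ of $Z\setminus\mathcal E$, Lemma A.2 and Jensen's formula give $\Delta\gamma(D(\zeta_0,r))=o(r)$. By the density theorem for Hausdorff measures ([19], Theorem 6.9), these points form a $\Delta\gamma$-null set. The remaining points are countable, and $\Delta\gamma$ has no atoms because $\gamma\ge0$.

Finally, $T(\bar\zeta)^*=T(\zeta)^{-1}$ gives $\gamma(\bar\zeta)=\gamma(\zeta)$, and $\mathbb R\subset Z$. If $\mu$ were zero, $\gamma$ would be harmonic and nonnegative on $\mathbb C$. It would then vanish identically, whereas $Z$ has zero area. ∎

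## 4. Growth of the transfer matrices

From now on positions are integers, $K$ is a compact subset of $\mathcal R$, and the constants $c,C,\kappa$ are deterministic. We often write $\gamma$ for $\gamma(\zeta)$.

**Proposition 4.1.** *The function $\gamma$ is continuous at each point of $\mathcal R$, so $\mathcal R$ is open. For every $\varepsilon>0$ there are $c>0$ and events $G_n$, which almost surely occur for all large $n$, with the following properties for large $n$ and $-n\le x\le y\le n$.*

(a) *On $G_n$ we have $\log\|T_{x,y}(\zeta)\|\le\gamma(\zeta)(y-x)+\varepsilon n$ for all $\zeta\in K$.*

(b) *If $\zeta\in K$ and the unit vector $v$ are $\mathcal O_{x,y}$-measurable, then*
$$\mathbb P\big(G_n\cap\{\log|T_{x,y}(\zeta)^{\pm1}v|<\gamma(\zeta)(y-x)-\varepsilon n\}\big)\le e^{-cn}.$$

*Proof.* By compactness it suffices to work near a point $\zeta_*\in\mathcal R$. By time reversal it suffices to treat the exponent $+1$. Put $\gamma_*=\gamma(\zeta_*)$ and $\delta=\varepsilon/10$.

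*Step 1 (Growth given the past).* Let
$$\phi_k=\min_{|v|=1}\mathbb E\big[\log|T_{0,k}(\zeta_*)v|\;\big|\;\mathcal F_0\big].$$
We claim that $\mathbb E\phi_k/k\to\gamma_*$. Choose an $\mathcal F_0$-measurable minimizer $v_k$. Let $\nu^k$ be the average over $0\le j<k$ of the laws of $(\theta^j\omega,[T_{0,j}v_k])$. Then $\mathbb E\phi_k/k=\int\log|A_0v|\,d\nu^k$.

Any limit point $\nu$ of $(\nu^k)$ is invariant under the skew product. The conditional measures $\nu^k_\omega$ are $\mathcal F_0$-measurable. So are the $\nu_\omega$, because $L^2(\mathcal F_0)$ is weakly closed.

Since $\gamma_*>0$, an invariant measure has the form $\nu_\omega=t\delta_{u(\omega)}+(1-t)\delta_{s(\omega)}$ with $t$ constant ([25], Chapter 5). If $t<1$, then $s$ is $\mathcal F_0$-measurable, contrary to Proposition 3.3(a). Thus $t=1$, which proves the claim.

*Step 2 (Adding the far future).* Let $F$ be bounded and $\mathcal F_k$-measurable. By the definition of $\beta$,
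$$\mathbb E\big|\mathbb E[F|\mathcal O_{0,L}]-\mathbb E[F|\mathcal F_0]\big|\le4\|F\|_\infty\,\beta(L-k).$$
So the reverse martingale $\mathbb E[F|\mathcal O_{0,L}]$ converges almost surely to $\mathbb E[F|\mathcal F_0]$. For fixed $k$, the functions $\log|T_{0,k}(\zeta)v|$ are equicontinuous in $(\zeta,v)$. We can therefore choose $k$, then $L_0\ge k$ and a disc $D$ around $\zeta_*$, so that
$$\phi=\inf_{L\ge L_0,\ \zeta\in D,\ |v|=1}\mathbb E\big[\log|T_{0,k}(\zeta)v|\;\big|\;\mathcal O_{0,L}\big],\qquad\bar\phi=\sup_{\zeta\in D}\log\|T_{0,k}(\zeta)\|$$
satisfy $\mathbb E\phi\ge k(\gamma_*-\delta)$ and $\mathbb E\bar\phi\le k(\gamma_*+\delta)$.

*Step 3 (Concentration).* Let $G_n$ be the event that all sums of $\phi\circ\theta^{jk}$ and of $\bar\phi\circ\theta^{jk}$, over consecutive $j$ with $|jk|\le n$, are within $\delta n$ of their means. By Birkhoff's theorem, $G_n$ occurs for all large $n$.

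Let $\zeta\in D$ and $v$ be $\mathcal O_{x,y}$-measurable. For $x\le jk\le y-L_0$ put
$$\Delta_j=\log|T_{x,(j+1)k}(\zeta)v|-\log|T_{x,jk}(\zeta)v|.$$
These variables are bounded, and their sum is $\log|T_{x,y}v|+O(1)$. Moreover $\mathbb E[\Delta_j|\mathcal O_{jk,y}]\ge\phi\circ\theta^{jk}$. Azuma's inequality for the filtration $(\mathcal O_{jk,y})_j$ gives
$$\sum_j\Delta_j\ge\sum_j\phi\circ\theta^{jk}-\delta n$$
outside an event of probability $e^{-cn}$.

For deterministic $\zeta$, taking expectations of the $\Delta_j$ and using $\bar\phi$ shows that $|\gamma-\gamma_*|\le\delta$ on $D$. This gives continuity and, with the last display, (b). Part (a) follows by submultiplicativity. ∎

We now adopt a convention. A statement involving $n$ is asserted almost surely for all large $n$. It is uniform in $\zeta\in K$ and in positions in $[-n,n]$, and so is every term $o(n)$. Replacing $n$ by a multiple extends it to positions in $[-Cn,Cn]$. We denote by $K'\subset\mathcal R$ a compact neighbourhood of $K$.

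Part (a) and Cauchy's estimates on discs of radius $1/n$ give
$$\|\partial_\zeta^iT_{x,y}(\zeta)\|\le e^{\gamma(y-x)+o(n)},\qquad i=0,1,2. \tag{4.1}$$

**Corollary 4.2.** *For each $n,x,y$, let $\mathcal L_{n,x,y}$ be an $\mathcal O_{x,y}$-measurable list of at most $n^4$ points of $K'\times\mathbb P^1(\mathbb C)$. Let $\kappa>0$. If $|v|=1$ and $(\zeta,[v])$ is within $e^{-\kappa n}$ of $\mathcal L_{n,x,y}$, then*
$$\log|T_{x,y}(\zeta)^{\pm1}v|=\gamma(y-x)+o(n).$$

*Proof.* For points of the list, use Proposition 4.1 and the Borel–Cantelli lemma. By (4.1), moving the point by $e^{-\kappa n}$ changes the vector $T_{x,y}^{\pm1}v$ by at most $e^{\gamma(y-x)-\kappa n+o(n)}$. ∎

The lists used below satisfy the size bound almost surely for large $n$. When it fails, we replace them by the empty list.

**Lemma 4.3.** *Let $\varepsilon>0$ and $y-x\ge\varepsilon n$.*

(a) *The function $f_{x,y}$ has at most $C(y-x)$ zeros in $K'$, with $C$ independent of $\varepsilon$.*

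(b) *There is $\kappa>0$ such that, if $\log|f_{x,y}(\zeta)|\le\gamma(y-x)-\varepsilon n$, then $\zeta$ is within $e^{-\kappa n}$ of a zero of $f_{x,y}$.*

(c) *Let $\kappa'>0$, and let $\zeta$ be within $e^{-\kappa'n}$ of a zero of $f_{x,y}$. For every interval $[x',y']$ that does not overlap $(x,y)$, and for $i=1,2$,*
$$\log|T_{x',y'}(\zeta)^{\pm1}e_i|=\gamma(y'-x')+o(n).$$

*Proof.* For $T\in SL_2(\mathbb C)$, the bound $|T_{12}T_{21}|\le|T_{11}T_{22}|+1$ gives
$$|Te_1|\,|T^{-1}e_2|\le2|T_{11}|\,\|T\|+1.$$
Apply Proposition 4.1 on $K'$ with a small $\delta$ in place of $\varepsilon$. For each fixed $\zeta\in K'$ we obtain
$$\mathbb P\big(G_n\cap\{\log|f_{x,y}(\zeta)|<\gamma(y-x)-4\delta n\}\big)\le2e^{-cn}. \tag{4.2}$$
By Fubini's theorem and the Borel–Cantelli lemma, the set
$$B=\{\zeta\in K':\log|f_{x,y}(\zeta)|<\gamma(y-x)-\varepsilon n/4\}$$
has area at most $e^{-cn/2}$. Jensen's formula at a point of $K'\setminus B$, together with (2.2), gives (a).

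For (b), take $\kappa=c/5$ and suppose that $f_{x,y}$ has no zero in $D(\zeta,e^{-\kappa n})$. By (4.1), for a suitable constant $o(n)$, the function $\gamma(\zeta)(y-x)+o(n)-\log|f_{x,y}|$ is positive and harmonic there. It is at least $\varepsilon n$ at the centre. By Harnack's inequality it is at least $\varepsilon n/3$ on the disc of half the radius. That disc then lies in $B$, contradicting the area bound.

For (c), apply Corollary 4.2. The list consists of the zeros in $K'$ of all the admissible $f_{x,y}$, paired with $e_1$ and $e_2$. ∎

*Proof of Theorem 2.2.* Only the convergence remains to be proved. By (4.1) and (4.2), almost surely $R^{-1}\log|f_{0,R}|\to\gamma$ almost everywhere in $\mathbb C^+$. These functions are subharmonic and locally uniformly bounded above, so they converge in $L^1_{\rm loc}$. Taking Laplacians gives the result. ∎

## 5. Localization and simplicity of solitons

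### 5.1. A finite interval

Let $\zeta\in K$ be a zero of $f_{l,r}$. Put $\Psi(y)=T_{l,y}e_1$ and $\Phi(y)=T_{y,r}^{-1}e_2$. Then $f_{l,r}=\det(\Psi(y),\Phi(y))$, so the two solutions are proportional at $\zeta$. As before, the centre $x$ is the first maximum of $|\Psi|$ in $[l,r]$.

**Proposition 5.1.** *For $l\le y\le r$ we have $\log|\Psi(y)|=\gamma(x-l)-\gamma|y-x|+o(n)$.*

*Proof.* Fix $\varepsilon>0$. Let $y_1$ be the first $y$ with $\log|\Psi(y)|<\gamma(y-l)-\varepsilon n$, or $y_1=r$ if there is none. On $[l,y_1]$, the function $\log|\Psi(y)|$ is within $\varepsilon n+o(n)$ of $\gamma(y-l)$.

Suppose $y_1<r$. Then $y_1-l\ge c\varepsilon n$ by (2.2), and $|f_{l,y_1}|\le|\Psi(y_1)|$. By Lemma 4.3(b) and (c),
$$\log|\Phi(y)|=\gamma(r-y)+o(n)\qquad\text{for }y\ge y_1.$$
So $\log|\Psi|$ decreases with slope $\gamma$ on $[y_1,r]$, up to $o(n)$. It follows that $|x-y_1|\le C\varepsilon n$, and the formula holds with error $C\varepsilon n$. Since $\varepsilon$ is arbitrary, the proof is complete. ∎

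**Proposition 5.2.** *Let $\varepsilon>0$ and $r-l\ge\varepsilon n$. At every zero $\zeta\in K$ of $f_{l,r}$,*
$$|f_{l,r}'(\zeta)|=e^{\gamma(r-l)+o(n)}.$$
*These zeros are therefore simple, with mutual distances at least $e^{-o(n)}$.*

*Proof.* The second assertion follows from the first by Taylor's formula and (4.1). For the first, only the lower bound is needed. We assume $x\le(l+r)/2$; otherwise exchange the roles of $\Psi$ and $\Phi$.

Fix $0<\delta<\varepsilon/4$ and let $y=x+\lceil\delta n\rceil$. We write $\Psi,\Phi$ for the values at $y$, regarded as functions of the spectral parameter. At $\zeta$, Proposition 5.1 gives
$$|\Psi|=e^{\gamma(y-l)-2\gamma\delta n+o(n)},\qquad|\Phi|=e^{\gamma(r-y)+o(n)}. \tag{5.1}$$
By Lemma 4.3(b), $\zeta$ is within $\rho=e^{-\kappa n}$ of a zero $z_0$ of $f_{l,y}$, for some $\kappa=\kappa(\delta)\in(0,1]$.

Let $\Psi^\#=|\det(\Psi',\Psi)|/|\Psi|^2$ be the speed of the line $[\Psi]$ in $\mathbb P^1(\mathbb C)$. We claim that
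$$\Psi^\#(\zeta)>e^{\kappa n/3}. \tag{5.2}$$

Suppose not. Let $P$ be the Taylor polynomial of $\Psi$ at $z_0$, of degree $d$. On $D(z_0,1)$ we have $e^{-Cn}\le|\Psi|\le e^{Cn}$. So $d$ can be chosen independently of $n$ in such a way that, on $\overline D(z_0,\rho)$, the lines $[P]$ and $[\Psi]$ are within $e^{-n}$ of each other and $|P^\#-\Psi^\#|\le1$. Then $\zeta$ belongs to
$$S=\{z:\ |z-z_0|\le\rho,\ \ |\det(P',P)|\le2e^{\kappa n/3}|P|^2\}.$$

This set is defined by two polynomial inequalities of bounded degree. Such a subset of a disc of radius $\rho$ has at most $C$ connected components, and any two points of a component are joined within it by a path of length at most $C\rho$ ([26], Chapter 4). Hence $[P]$ varies by at most $Ce^{-2\kappa n/3}$ on each component.

Choose one point $(z,[P(z)])$ in each component. Do this for every $l\le y-\delta n$ and every zero $z_0\in K'$ of $f_{l,y}$. The result is an $\mathcal F_y$-measurable list of at most $Cn^2$ points, and $(\zeta,[\Psi(\zeta)])$ is within $e^{-\kappa n/2}$ of it. By Corollary 4.2, the eigenfunction grows by the factor $e^{\gamma(r-y)+o(n)}$ between $y$ and $r$. By Proposition 5.1 it decays by that factor. Since $r-y\ge\varepsilon n/5$, this is a contradiction, and (5.2) holds.

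Finally, $f'_{l,r}=\det(\Psi',\Phi)+\det(\Psi,\Phi')$. At $\zeta$ this gives
$$|f_{l,r}'|\ge|\Psi|\,|\Phi|\,\big(\Psi^\#-|\Phi'|/|\Phi|\big).$$
By (4.1) and (5.1), $|\Phi'|/|\Phi|\le e^{o(n)}$. Hence $|f'_{l,r}(\zeta)|\ge e^{\gamma(r-l)-2\gamma\delta n-o(n)}$, with $\delta$ arbitrarily small. ∎

Theorem 2.3 is the case $[l,r]=[0,R]$, $n=R$ of these two propositions.

### 5.2. The whole line

We call $(\zeta,x)$ a *peak of width $t$* if some nonzero solution at $\zeta$ satisfies $|\Psi(y)|\le|\Psi(x)|$ for all integers $y$ with $|y-x|\le t$. This property depends only on the potential in $[x-t,x+t]$.

**Lemma 5.3.** *Let $\varepsilon>0$, and let $(\zeta,x)$ be a peak of width $\varepsilon n$.*

(a) *There is $\kappa=\kappa(\varepsilon,K)>0$ with the following property. If $[l,r]$ contains $[x-\varepsilon n,x+\varepsilon n]$, then $f_{l,r}$ has a zero within $e^{-\kappa n}$ of $\zeta$, with centre $x+o(n)$.*

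(b) *If $(\zeta',x')$ is also a peak of width $\varepsilon n$ and $|\zeta-\zeta'|\le e^{-\varepsilon n}$, then $x'=x+o(n)$.*

*Proof.* Normalize $|\Psi(x)|=1$ and let $t=\lfloor\delta n\rfloor$, with $0<\delta\le\varepsilon$. For a unit vector $v$, the component of $T_{x-t,x}v$ orthogonal to $\Psi(x)$ has length $|\det(v,\Psi(x-t))|\le1$. The component along $\Psi(x)$ is not expanded by $T_{x,x+t}$. Therefore
$$\|T_{x-t,x+t}(\zeta)\|\le\|T_{x-t,x}\|+\|T_{x,x+t}\|\le e^{\gamma t+o(n)}. \tag{5.3}$$
By Lemma 4.3(b), $\zeta$ is exponentially close to a zero of $f_{x-t,x+t}$. So Lemma 4.3(c) applies outside $[x-t,x+t]$ at every parameter exponentially close to $\zeta$.

For (a), take $\delta=\varepsilon$ in (5.3). Submultiplicativity gives $|f_{l,r}(\zeta)|\le e^{\gamma(r-l)-\gamma\varepsilon n+o(n)}$, and Lemma 4.3(b) provides the zero. For each $\delta$, its eigenfunction grows at rate $\gamma$ from $l$ to $x-t$ and from $r$ to $x+t$. By Proposition 5.1, its centre is within $\delta n+o(n)$ of $x$.

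For (b), suppose $|x-x'|>2\delta n$. Then $\|T_{x'-t,x'+t}(\zeta')\|=e^{2\gamma t+o(n)}$, which contradicts (5.3) for the second peak. ∎

Suppose that $\zeta\in\mathcal R$ has a nonzero solution whose norm attains its maximum over $\mathbb Z$. The proof above, applied for all large $n$ and small $\delta$, gives $n^{-1}\log\|T_{0,\pm n}(\zeta)\|\to\gamma$. By the deterministic form of Oseledets' theorem [22], the solution decays exponentially in both directions and is unique up to a factor.

Let $\Xi$ be the set of pairs $(\zeta,x)$, where $\zeta$ is such a parameter and $x$ is the first maximum of its solution. Its law is invariant under shifts of $x$.

**Proposition 5.4.** *Let $0<\varepsilon<1/2$. There is $\kappa>0$ for which the following hold.*

(a) *For every peak $(\zeta,x)$ of width $\varepsilon n$ there is $(\zeta',x')\in\Xi$ with $|\zeta-\zeta'|\le e^{-\kappa n}$ and $x'=x+o(n)$.*

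(b) *The parameters of distinct points of $\Xi\cap(K\times[-n,n])$ are at least $e^{-o(n)}$ apart.*

(c) *$\mathbb E\,\Xi(B\times\{0\})=\mu(B)$ for Borel sets $B\subset\mathcal R$.*

(d) *For large $R$ there is a partial matching between the $(\zeta_j,x_j)$ and the points of $\Xi$ with centre in $[0,R)$. Matched points differ by at most $e^{-\kappa R}$ in parameter and by $o(R)$ in centre. At most $C\varepsilon R$ points with parameter in $K$ are unmatched.*

*Proof.* (a) Put $n_j=2^jn$. We apply Lemma 5.3(a) repeatedly and obtain zeros $\zeta^{(j)}$ of $f_{-n_j,n_j}$, $j\ge1$, with centres $x^{(j)}$. Each step moves the parameter by at most $e^{-\kappa n_j}$ and the centre by $o(n_j)$. By induction $|x^{(j)}|\le3n_j/4$. So $(\zeta^{(j)},x^{(j)})$ is a peak of width $n_j/4$, and the construction continues. Let $\zeta'=\lim\zeta^{(j)}$.

Suppose that $n_j<|x^{(k)}|\le2n_j$ for some $j\ge1$. Then $k>j$, and Lemma 5.3(b) at scale $n_j$ gives $x^{(k)}=x^{(j)}+o(n_j)$, which is impossible. So $|x^{(k)}|\le2n$ for all $k$.

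The normalized eigenfunctions therefore have a limit point that solves (2.1) at $\zeta'$ and attains its maximum. Thus $(\zeta',x')\in\Xi$ for some $x'$. The same argument gives $|x'|\le2n$, and then Lemma 5.3(b) gives $x'=x+o(n)$.

(b) Suppose that two distinct parameters are at distance $\Delta\le e^{-\delta n}$, where $\delta>0$ is small. Choose $m\ge2n$ with $e^{-\delta(m+1)/2}<\Delta\le e^{-\delta m/2}$. By Lemma 5.3(a), each is within $e^{-\delta m}$ of a zero of $f_{-m,m}$. These two zeros are distinct and exponentially close, contrary to Proposition 5.2.

(c), (d) Part (a) and Lemma 5.3(a) give a partner to every point of either set with parameter in $K$ and centre in $[\varepsilon R,R-\varepsilon R]$. Partners are unique by (b) and Proposition 5.2.

Consider an eigenvalue with $x_j<\varepsilon R$, and let $y=\lceil2\varepsilon R\rceil$. By Proposition 5.1, $|f_{0,y}(\zeta_j)|\le e^{o(R)}$. By Lemma 4.3, $\zeta_j$ is then exponentially close to one of at most $C\varepsilon R$ zeros of $f_{0,y}$. By separation there are at most $C\varepsilon R$ such eigenvalues. The same holds at the right end.

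Now sum a continuous function $g\ge0$, supported in $K$, over both sets and divide by $R$. Apply the ergodic theorem to $\Xi$ and Theorem 2.2 to the $\zeta_j$, and let $\varepsilon\to0$. This gives (c). The ergodic theorem then bounds the number of points of $\Xi$ near the two ends by $C\varepsilon R$, which completes (d). ∎

## 6. Poisson statistics of solitons

*Proof of Theorem 2.4.* By Theorem 2.2 it suffices to integrate over compact sets $K\subset\mathcal R$.

*Step 1 (Reduction to $\Xi$).* Choose $\Lambda$ so that $\varphi$ is supported in $\{t<\Lambda\}$ in case (a), or in $\{\pi|w|^2<\Lambda\}$ in case (b). Let $D_R(z)$ be the largest open disc centred at $z$ with $R\mu(D_R(z))\le\Lambda$, and let $r_R(z)$ be its radius. Let $D_R^+(z)$ be the concentric disc of radius $r_R(z)+R^{-p}$, with $p$ given by Lemma A.3. Put
$$K_R=\{z\in K:\ r_R(z)\le R^{-1/3},\ \ R\mu(D_R^+(z))\le\Lambda+1\}.$$
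By that lemma, $\mu(K\setminus K_R)\to0$.

We use a covering bound due to Stone [23]:
$$\mu\{z\in K_R:\ \zeta\in D^+_R(z)\}\le C/R\qquad\text{for every }\zeta. \tag{6.1}$$
To see it, cut the plane into six equal sectors with vertex $\zeta$. If $z$ belongs to the set, then every point of the same sector that is no farther from $\zeta$ lies in $D_R^+(z)$.

Let $F(\zeta,x)$ be the value of $\varphi$ at the rescaled point. For almost every admissible $z$, it has three properties:

- It vanishes for $\zeta\notin D_R(z)$ when $R$ is large.
- It changes by $o(1)$ when $\zeta$ moves by $R^{-p}$ and $x$ moves by $o(R)$.
- $\sum_{0\le x<R}\int(1-e^{-F(\zeta,x)})\,d\mu(\zeta)\to\int(1-e^{-\varphi})$.

In case (a) these follow from Lemma A.3. In case (b) they follow from Lebesgue differentiation.

By Proposition 5.4(d) and (6.1), the points $z\in K_R$ for which $D_R^+(z)$ contains an unmatched parameter have measure at most $C\varepsilon$. For the other $z$,
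$$\Big|\sum_jF(\zeta_j,x_j)-\sum_{(\zeta,x)\in\Xi,\ 0\le x<R}F(\zeta,x)\Big|\le o(1)\;\Xi\big(D_R^+(z)\times[0,R)\big).$$
The last factor has mean at most $\Lambda+1$. It therefore suffices to prove the theorem for $\Xi$.

*Step 2 (Absence of clusters).* Define
$$S_{R,\delta}=R\sum_{(\zeta,0)\in\Xi}\mu\big\{z\in K_R:\ \zeta\in D_R(z),\text{ and another point of }\Xi\text{ lies in }D_R(z)\times[0,\delta R]\big\}.$$
We claim that
$$\lim_{\delta\to0}\limsup_{R\to\infty}\mathbb ES_{R,\delta}=0. \tag{6.2}$$
By (6.1), $S_{R,\delta}\le C\,\Xi(K'\times\{0\})$. This bound is integrable and independent of $R$, so we may discard events of small probability.

Let $\kappa$ be the constant of Proposition 5.4 for $K'$ and $\varepsilon=1/4$. Put $n=\lceil2p\kappa^{-1}\log R\rceil$, and denote the other point by $(\zeta',x')$.

If $x'\le4n$, Proposition 5.4(b) gives $|\zeta-\zeta'|\ge R^{-o(1)}$. This exceeds the diameter of $D_R(z)$, so we may assume $x'>4n$.

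Couple $\omega$ with two mutually independent sequences $\omega^-$ and $\omega^+$ of law $\mathbb P$. We can do so in such a way that, with probability at least $1-\beta(n)$, we have $\omega=\omega^-$ on $(-\infty,n)$ and $\omega=\omega^+$ on $[2n,\infty)$. Write $\Xi^\pm=\Xi(\omega^\pm)$.

On this event $(\zeta',x')$ is a peak of width $x'/2$ for $\omega^+$. We apply Proposition 5.4(a) at scale $x'$. Outside an event of probability $o(1)$, it gives a point of $\Xi^+$ in $D_R^+(z)\times[0,2\delta R]$.

Similarly, $(\zeta,0)$ is a peak of width $n$ for $\omega^-$. So $\Xi^-$ has a point $(\zeta^-,x^-)$ with $|\zeta^--\zeta|\le e^{-\kappa n}$ and $|x^-|\le n$. If $|x^-|$ is large, Lemma 5.3(b) at scale $|x^-|$ gives the contradiction $|x^-|\le|x^-|/2$. Hence $|x^-|\le L_0(\omega^-)$, where $L_0$ is a finite random variable that does not depend on $R$.

Discard also the event that $L_0(\omega^-)$ or $\Xi(K'\times\{0\})$ exceeds a large constant $L$. On what remains,
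$$S_{R,\delta}\le LR\int_{K_R}\Xi^-\big(D_R^+(z)\times[-L,L]\big)\;\Xi^+\big(D_R^+(z)\times[0,2\delta R]\big)\,d\mu(z).$$
By independence and Proposition 5.4(c), the right side has mean at most $CL^2(\delta+1/R)$. Letting $R\to\infty$, then $\delta\to0$, then $L\to\infty$ proves (6.2).

*Step 3 (Independent blocks).* Cut $[0,R)$ into $M$ blocks $B_i=[y_{i-1},y_i)$, where $y_i=\lfloor iR/M\rfloor$. For $\varepsilon\ll1/M$, obtain the *core* $\widehat B_i$ by removing $\lfloor\varepsilon R/2\rfloor$ cells at each end of $B_i$.

By absolute regularity, $\omega$ can be coupled with independent sequences $\omega^1,\dots,\omega^M$ of law $\mathbb P$ so that, with probability $1-o(1)$, we have $\omega=\omega^i$ on $\widehat B_i$ for every $i$. By Proposition 5.4(c), points with parameter in $D_R^+(z)$ and centre within $2\varepsilon R$ of some $y_i$ occur in one of these processes with probability at most $C_M\varepsilon$. The other points are peaks of width $\varepsilon R$ inside a core. They are matched in both directions by Proposition 5.4(a) and (b).

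Since $\varepsilon$ is arbitrary, the Laplace functional of $\Xi$ equals
$$\prod_{i=1}^M\mathbb E\exp\Big(-\sum_{(\zeta,x)\in\Xi,\ x\in B_i}F(\zeta,x)\Big)+o(1).$$
Let $N_i=\Xi(D_R(z)\times B_i)$. The $i$th factor is
$$1-\sum_{x\in B_i}\int(1-e^{-F(\zeta,x)})\,d\mu(\zeta)+O\big(\mathbb E[N_i;\,N_i\ge2]\big).$$
Hence the product is
$$\exp\Big(-\int(1-e^{-\varphi})\Big)+o(1)+O\Big(\frac1M+\sum_i\mathbb E[N_i;\,N_i\ge2]\Big).$$
If $N_i\ge2$, at least half of the $N_i$ points have another one at the same site or to their right. By stationarity, the integral of the last sum over $K_R$ is at most $2\,\mathbb ES_{R,2/M}$. Letting $M\to\infty$ and using (6.2) completes the proof. ∎

## 7. Phases of solitons

In this section the $A_k$ are independent. Set $\Gamma=\{z:(\operatorname{tr}h_+(z))^2\in\mathbb R\}$ and fix $z\in\mathcal R\setminus\Gamma$. Represent the lines $u$ and $s$ at $z$ by unit vectors, measurable with respect to $\mathcal F_0$ and $\mathcal F^0$ respectively. For $J=[x,y]$ and an integer $k\ne0$, put
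$$W_J=\det\big(T_{x,y}(z)\,u(\theta^x\omega),\;s(\theta^y\omega)\big)\ne0,\qquad\chi_k(w)=(w/|w|)^k.$$

**Lemma 7.1.** *As $m\to\infty$, $\mathbb E[\chi_k(W_{[-m,m]})\,|\,\mathcal O_{-m,m}]\to0$ in $L^2$.*

*Proof.* If $J\subset J'$, the ratio $W_{J'}/W_J$ is $\mathcal O_J$-measurable. So the subspaces $\overline{\chi_k(W_J)}\,L^2(\mathcal O_J)$ decrease as $J$ grows. The projections of the function $1$ onto them converge to some $g$, and we must show that $g=0$.

By the zero–one law, $|g|$ is constant. Suppose that it is nonzero. For every $J$, the product $g\chi_k(W_J)$ is $\mathcal O_J$-measurable. When $J$ is translated to infinity, the distance from $g$ to $L^2(\mathcal O_J)$ tends to zero. So does the distance from $\chi_k(W_J)$ to $L^2(\mathcal O_J)$. By stationarity the latter distance is zero, so $\chi_k(W_J)$ is $\mathcal O_J$-measurable.

Take $J=[-m,m]$. Choose the cells of its left half in two independent ways, and do the same for its right half. We obtain unstable lines $u,u'$ and stable lines $s,s'$ at the origin, whose cross ratio satisfies
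$$\chi_k\Big(\frac{\det(u,s)\det(u',s')}{\det(u,s')\det(u',s)}\Big)=1 .$$
As $m\to\infty$ the four lines become independent. So this identity holds, whenever the determinants are nonzero, for all $u,u'$ and $s,s'$ in the supports $\mathcal U$ and $\mathcal S$ of the two laws. These laws have no atoms, since a fixed vector almost surely grows in both directions by Corollary 4.2.

Fix distinct $s_1,s_2,s_3\in\mathcal S$. Given $u\in\mathcal U$ different from them, take $u'\in\mathcal U\setminus\{u\}$ close to $u$. The cross ratios of $u,u',s_i,s_j$ are close to $1$, hence real. So $u$ lies on the circle through $s_1,s_2,s_3$.

Almost surely $A_0(z)\mathcal U\subset\mathcal U$, so $A_0(z)$ preserves this circle. Then $h_+(z)$ preserves it too, and the square of its trace is real. This contradicts $z\notin\Gamma$. ∎

*Proof of Theorem 2.5.* We keep the notation of Section 6. We discard events whose probability, integrated in $z$, vanishes when $R\to\infty$, then $\varepsilon\to0$, then $M\to\infty$.

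Let $\mathcal B$ be the $\sigma$-algebra generated by the cores. Consider the zeros $\hat\zeta_j\in D_R(z)$ of the functions $f_{\widehat B_i}$ whose centres $\hat x_j$ are at least $\varepsilon R$ from the ends of $B_i$. This configuration is $\mathcal B$-measurable. By Lemmas 5.3 and A.3, Proposition 5.4 and Section 6, we may assume that it is in bijection with the eigenvalues in $D_R(z)$, with exponentially small errors in parameter and errors $o(R)$ in centre. We may also assume that its size is bounded and that its centres lie in distinct blocks other than $B_1$ and $B_M$.

Let $e$ be an independent, uniformly distributed unit vector, on which we also condition. Set
$$\hat b_j=e^{-i\hat\zeta_jR}\,\frac{\det(T_{0,\hat x_j}(\hat\zeta_j)e_1,\ e)}{\det(T_{\hat x_j,R}(\hat\zeta_j)^{-1}e_2,\ e)} .$$
With $\zeta_j$ in place of $\hat\zeta_j$, this expression equals $b_j$. By Proposition 5.1, both vectors then have the largest size allowed by (4.1), up to $e^{o(R)}$. Hence $\hat b_j/b_j\to1$ in probability.

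By Weyl's criterion, it remains to show that $\mathbb E[\prod_j(\hat b_j/|\hat b_j|)^{k_j}\,|\,\mathcal B]\to0$ in probability whenever the integers $k_j$ are not all zero. The function
$$k(y)=\sum_{\hat x_j>y}k_j-\sum_{\hat x_j<y}k_j$$
jumps by $-2k_j$ across the block containing $\hat x_j$. So $k(y)\ne0$ for some $y=y_i$ with $0<i<M$. Fix $m$ and let $J=[y-m,y+m]$. We can write
$$\hat b_j^{\pm1}=C_j\det\big(T_J(\hat\zeta_j)u_j,\ s_j\big),$$
where the sign is that of $\hat x_j-y$, and $C_j,u_j,s_j$ do not depend on the cells in $J$.

For fixed $L$, the vector $u_j$ is proportional to $T_{y-m-L,y-m}(\hat\zeta_j)v$, where $v$ is independent of those $L$ cells. As $R\to\infty$ we may replace $\hat\zeta_j$ by $z$ in this matrix. By Proposition 4.1, with probability tending to one as $L\to\infty$, it expands both $v$ and the unstable line by at least $e^{\gamma L/2}$. Their images are then at angle $O(e^{-\gamma L})$. So the distance from $[u_j]$ to the unstable line at $y-m$ tends to zero in probability. The same holds for $[s_j]$ and the stable line at $y+m$.

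Consequently
$$\prod_j(\hat b_j/|\hat b_j|)^{k_j}=C\,\chi_{k(y)}(W_J)+o(1)$$
in probability, where $|C|=1$ and $C$ does not depend on the cells in $J$. We condition on $\mathcal O_J\supset\mathcal B$, let $m\to\infty$, and apply Lemma 7.1. ∎

## 8. Conclusion and comments

A long random pulse creates solitons at a rate proportional to its length. Each is determined, up to an exponentially small error in its eigenvalue, by a short piece of the pulse. Solitons with nearby eigenvalues come from independent, uniformly distributed places. The law of the pulse enters these statistics only through the function $\gamma$, however strong or slowly varying the noise is.

The convergence in Theorems 2.4 and 2.5 is proved in measure with respect to the base point, not at each base point. We have treated the phases only for independent cells. Gaussian pulses with analytic paths are not absolutely regular and would need a different argument.

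## Appendix: Technical lemmas

**Lemma A.1.** *Let $T,\widetilde T$ be the transfer matrices of two different integrable potentials on one interval. Let $S,\widetilde S$ be those of two different integrable potentials on another. Then $H_+=T^{-1}\widetilde T$ and $H_-=\widetilde SS^{-1}$ have nonconstant traces, and $\operatorname{tr}[H_+,H_-]\not\equiv2$.*

*Proof.* On an interval of length $L$, the Volterra equations for (2.1) give the standard limits
$$T(\xi)\operatorname{diag}(e^{i\xi L},e^{-i\xi L})\to I\quad(\xi\to+\infty),\qquad e^{-\eta L}T(i\eta)\to\operatorname{diag}(1,0)\quad(\eta\to+\infty).$$

Assume first that $T\not\equiv\widetilde T$ and $S\not\equiv\widetilde S$. If $\operatorname{tr}H_\pm$ were constant, it would equal $2$ by the first limit. Since $H_\pm$ is unitary on $\mathbb R$, this would force $H_\pm\equiv I$.

So the traces are nonconstant entire functions of exponential type, real and bounded on $\mathbb R$. Their types $\tau_\pm$ are therefore positive. By the Ahlfors–Heins theorem ([3], Section 7.2), $\eta^{-1}\log|\operatorname{tr}H_\pm(i\eta)|\to\tau_\pm$ outside a set of finite logarithmic length. Thus both traces tend to infinity along a common sequence $\eta\to\infty$.

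Suppose that $H_+$ and $H_-$ have a common unit eigenvector $v$ at each point of this sequence. If $|v_1|\ge|v_2|$ along a subsequence, the equation $\widetilde Tv=\lambda Tv$ and the second limit give $\lambda\to1$. Otherwise we use $S^{-1}v=\lambda\widetilde S^{-1}v$. The rescaled inverses tend to $\operatorname{diag}(0,1)$, so again $\lambda\to1$. In both cases one trace tends to $2$ along a subsequence, a contradiction.

It remains to see that the transfer matrix determines the potential. Suppose that two potentials have the same transfer matrix, and split the interval at any point, so that $TS=\widetilde T\widetilde S$. Then $H_+=H_-^{-1}$. These matrices commute, so by what we have just proved they equal $I$. Thus $S=\widetilde S$ for every splitting point, and the potentials coincide. ∎

**Lemma A.2.** *If $\zeta_0\notin\mathcal E$ is a nonisolated point of $Z$, then $\gamma(\zeta)=o(|\zeta-\zeta_0|)$.*

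*Proof.* We use Proposition 3.3(b).

*Step 1 (Boundedness on an arc).* Near $\zeta_0$, the set $\{\operatorname{tr}h_+\in\mathbb R\}$ is a regular analytic arc $\mathcal I$ that contains $Z$.

To a pair $(H_+,H_-)$ attach the matrices $(B_1,\dots,B_4)=(I,H_+,H_-,H_+H_-)$. Let $\mathcal G_{ij}=\operatorname{tr}(B_iB_j^{-1})$ be their Gram matrix for the nondegenerate quadratic form $2\det$. If the pair is unitary for some positive Hermitian form, then $\mathcal G$ is real and positive semidefinite.

At $\zeta_0$, the pair $(h_+,h_-)$ is a limit of such pairs. It has no common eigenvector, so its $B_i$ form a basis of the $2\times2$ matrices. Its Gram matrix is therefore positive definite. Shrink $\mathcal I$ and choose a neighbourhood $\mathcal N$ of $(h_+,h_-)$ so that, on $\mathcal N\times\mathcal I$, the $B_i$ and their dual basis are bounded and $\operatorname{Re}\mathcal G$ is uniformly positive definite.

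Let $\Omega_0$ be an event of positive probability on which $\mathcal H_\omega$ meets $\mathcal N$ and $Q_\omega(\zeta_0)$ is uniformly equivalent to the Euclidean form. Suppose that $\omega$ and $\theta^\tau\omega$ lie in $\Omega_0$, with corresponding bases $B_i$ and $\widetilde B_i$. Put $T=T_{0,\tau}$ and $g=T^{-1}\widetilde B_jT$.

Along a fixed sequence of points of $Z$ accumulating at $\zeta_0$, the matrices $B_i$ and $g$ are almost surely unitary for the same form. So $\mathcal G$ and $\operatorname{tr}(gB_i^{-1})$ are real at these points. By analyticity they are real on $\mathcal I$. Hence on $\mathcal I$ we have $g=\sum c_iB_i$ with $c$ real and $c^T\mathcal Gc=2\det g=2$. So $g$ is bounded. Conjugation by $T$ is thus a bounded map, and
$$\|T_{0,\tau}\|\le C\quad\text{on }\mathcal I .$$
By (2.2) and the two-constants theorem on each side of $\mathcal I$, followed by Cauchy's estimate, we obtain near $\zeta_0$
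$$\|T_{0,\tau}(\zeta)\|+\tau^{-1}\|T'_{0,\tau}(\zeta)\|\le Ce^{C\tau|\zeta-\zeta_0|}. \tag{A.1}$$

*Step 2 (Differentiation).* Let $\tau_k$ be the $k$th return time to $\Omega_0$. It is integrable for the conditional expectation $\mathbb E_0$ given $\Omega_0$. We measure norms with the forms $Q(\zeta_0)$, for which the transfer matrices at $\zeta_0$ are isometries. Subadditivity for the induced cocycle gives
$$\gamma(\zeta)\,\mathbb E_0\tau_k\le\mathbb E_0\log\|T_{0,\tau_k}(\zeta)\|_Q .$$
By (A.1), the integrand is at most $C\tau_k|\zeta-\zeta_0|$. Put $X_n=T_{0,n}(\zeta_0)^{-1}T'_{0,n}(\zeta_0)$. The reverse Fatou lemma gives, for every $k$,
$$\limsup_{\zeta\to\zeta_0}\frac{\gamma(\zeta)}{|\zeta-\zeta_0|}\le\frac1k\,\mathbb E_0\|X_{\tau_k}\|_Q . \tag{A.2}$$

*Step 3 (The right side tends to zero).* We have
$$X_{n+n'}(\omega)=X_n(\omega)+T_{0,n}^{-1}\,X_{n'}(\theta^n\omega)\,T_{0,n}.$$
In $Q$-orthonormal frames, $X_{\tau_k}$ is therefore a Birkhoff sum of an integrable function over an $SU(2)$ extension of the induced map. So $X_{\tau_k}/k$ converges almost surely and in $L^1$, to the same limit as $k\to+\infty$ and as $k\to-\infty$.

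It follows that, for almost every $\omega\in\Omega$, the ratio $X_n/n$ tends to a limit $X(\omega)$ along the visits to $\Omega_0$, in both directions. For general $n$, the increment of $X_n$ since the last visit has a $Q$-norm that is a fixed finite function of $\theta^n\omega$. Hence $X_n/n\to X$ in probability as $n\to\pm\infty$.

Thus $X$ is both $\mathcal F^0$-measurable and $\mathcal F_0$-measurable, and $X(\theta\omega)=A_0X(\omega)A_0^{-1}$. By Lemma 3.2, on $\Omega_0$ it commutes with a basis $B_1,\dots,B_4$. Since it is traceless, $X=0$. Letting $k\to\infty$ in (A.2) proves the lemma. ∎

**Lemma A.3.** *With the notation of Section 6, there is $p\ge1$ such that, for $\mu$-almost every $z\in K$, we have $r_R(z)\le R^{-1/3}$ for large $R$, and*
$$\sup_{0\le r\le r_R(z)}R\,\mu\big\{\zeta:\ \big||\zeta-z|-r\big|\le R^{-p}\big\}\longrightarrow0 .$$

*Proof.* We use the differentiation theorem for Radon measures ([19], Chapter 2). It gives $\liminf_{r\to0}r^{-2}\mu(D(z,r))>0$ for $\mu$-almost every $z$. This proves the first assertion.

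*Step 1 (A Hölder bound).* Take the events $G_n$ of Proposition 4.1 for $K'$ and $\varepsilon=\frac14\min_{K'}\gamma$. Suppose that $(\zeta,0)\in\Xi$ and $|\zeta-z|\le e^{-Cn}$, with $C$ large. On $G_n$, the first inequality in (5.3) gives
$$\|T_{-n,n}(z)\|\le2e^{\gamma(\zeta)n+\varepsilon n}+1.$$
For fixed $z$, Proposition 4.1(b) bounds the probability of this by $e^{-cn}$.

Let $\mu_L$ be the mean of $\Xi(\cdot\times\{0\})$ on the event that $\Xi(K'\times\{0\})\le L$ and that $G_n$ occurs for all $n\ge L$. Then $\mu_L(D(z,r))\le C_Lr^\alpha$, with $\alpha=c/C$. By Proposition 5.4(c), $\mu_L$ increases to $\mu$ on $K'$. Differentiating $\mu_L$ with respect to $\mu$ shows that $\mu(D(z,r))=O(r^\alpha)$ for $\mu$-almost every $z\in K$.

So, up to a null set, $K$ is a countable union of sets $E$ for which $\mu'=\mu|_E$ gives mass at most $Cr^\alpha$ to every disc of radius $r$.

*Step 2 (Thin annuli).* Put $h=R^{-p}$ with $p=\max(1,28/\alpha)$. Call $z\in K$ *bad* if some annulus $\{||\zeta-z|-r|\le h\}$ with $r\le1$ has $\mu'$-mass at least $R^{-2}$.

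Consider two such annuli whose centres are at least $h^{1/2}$ apart. Subtracting the equations of the two circles shows that their intersection lies in a strip of width $Ch^{1/2}$. It is therefore covered by two discs of radius $Ch^{1/4}$, and has $\mu'$-mass at most $CR^{-7}$.

If there were $R^3$ bad points at mutual distances at least $h^{1/2}$, inclusion–exclusion would give $\mu'(K)\ge R-CR^{-1}$. This is false for large $R$. So the bad points are covered by $R^3$ discs of radius $h^{1/2}$, and have $\mu'$-mass $O(R^{-11})$. By the Borel–Cantelli lemma, almost every $z\in E$ is bad for only finitely many $R$.

For such $z$ and large $R$, the closed disc $\overline{D_R^+(z)}$ has $\mu'$-mass at most $\Lambda/R+R^{-2}$. If $z$ is also a $\mu$-density point of $E$, the part of this disc outside $E$ has mass $o(1/R)$. This proves the second assertion. ∎
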